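# The swap conjecture for finite groups and the connectivity of generating graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two generating $d$-tuples of a finite group are joined by a sequence of generating $d$-tuples in which consecutive terms differ in one entry. This is the swap conjecture of Tennant and Turner for finite groups. It follows that the generating graph of every finite group is connected once its isolated vertices are removed.

## 1. Introduction

Let $d(G)$ be the minimal number of generators of a group $G$. The *swap graph* $\Sigma_d(G)$ has the generating $d$-tuples of $G$ as vertices, two being adjacent if they differ in one entry. Tennant and Turner [TT] conjectured that it is always connected. Roman'kov [Ro] found an infinite counterexample, but the finite case remained open (see [AL]).

The *generating graph* joins $x$ and $y$ when $\langle x,y\rangle=G$. Let $\Delta(G)$ be its subgraph on the non-isolated vertices. It has been conjectured for over a decade that $\Delta(G)$ is connected for every finite $G$ [LN, Conjecture 1].

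The best previous results for finite $G$ are as follows.

- $\Sigma_d(G)$ is connected if $d>d(G)$ (Crestani–Lucchini [CL1]) or if $G$ is soluble (Di Summa–Lucchini [DS]).
- $\Delta(G)$ is connected if $G$ is soluble [CL2], if $G$ is characteristically simple [CL3], or if every proper quotient of $G$ is cyclic (Burness–Guralnick–Harper [BGH]).
- Lucchini and Nemmi [LN] proved that $\Delta(G)$ is connected for all sufficiently large almost simple groups, and reduced the conjecture to groups with trivial soluble radical. For $d(G)\ge3$ they proved that the "rank graph" is connected, which is a consequence of the swap conjecture.

We settle both conjectures.

**Theorem A.** *For every finite group $G$ and every $d\ge d(G)$, the graph $\Sigma_d(G)$ is connected.*

**Corollary B.** *For every finite $2$-generated group $G$, the graph $\Delta(G)$ is connected.*

Indeed, adjacent vertices of $\Sigma_2(G)$ give edges of $\Delta(G)$ with a common end. By [AL, §2], Theorem A also proves Acciarri and Lucchini's conjecture that their graphs $\Gamma^*_{a,b}(G)$ are always connected.

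One ingredient may be of independent interest. It strengthens the fact, due to Costantini, Lucchini and Nemmi [CLN], that two commuting outer automorphisms have commuting lifts.

**Theorem C.** *Let $N$ be a direct power of a non-abelian finite simple group. Every $z\in\mathrm{Out}(N)$ has a lift $\gamma\in\mathrm{Aut}(N)$ such that $C_{\mathrm{Aut}(N)}(\gamma)$ maps onto $C_{\mathrm{Out}(N)}(z)$.*

**Method.** Cameron, Freedman and Roney-Dougal [CFR] join two vertices of the non-commuting, non-generating graph by searching for a common neighbour inside a normal subgroup. The unsuitable choices form two proper subgroups, which cannot cover it. We use this fact in one step for abelian chief factors. For non-abelian ones, our argument is similar in that two sets of density less than $1/2$ cannot cover a coset. Almost simple groups need further arguments. The proof depends on the classification of finite simple groups through the results in §2.

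## 2. Quoted results and notation

Throughout, $S$ is a non-abelian finite simple group, and elements of $\mathrm{Out}(S)$ are regarded as cosets of $S$. Call $g\in\mathrm{Aut}(S)$ *non-split* if $\langle g\rangle\cap S\ne1$.

**(Q1)** [BGH, Theorems 1 and 2.9] Let $a\in\mathrm{Out}(S)$, $1\ne t\in\langle S,a\rangle$ and $1\ne t'\in S$. There is $h\in a$ with $\langle t,h\rangle=\langle t',h\rangle=\langle S,a\rangle$. Unless $\langle S,a\rangle\cong\mathrm{Sym}(6)$, we may take $h$ non-split. (To place $h$ in $a$, replace it by a suitable generator of $\langle h\rangle$.)

**(Q2)** [MQR] Independent uniform elements of two given cosets of $S$ generate a group containing $S$ with probability at least $53/90$. For three cosets the probability is at least $139/150$. (By Gaschütz's lemma, these are the conditional probabilities bounded in [MQR].)

**(Q3)** [FG, Theorem 9.1] The class number of an almost simple group $H$ satisfies $k(H)\le|H|^{0.41}$.

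**(Q4)** $\mathrm{Out}(S)$ is soluble, and every automorphism of $S$ fixes a non-identity element [Row]. Also $|\mathrm{Out}(S)|^3\le|S|/5$. This follows from the standard bound $|\mathrm{Out}(S)|\le\log_2|S|$ when $|S|>14000$, and by inspection otherwise.

**(Q5)** [Du] If $K$ is finite soluble and $d>d(K)$, all generating $d$-tuples of $K$ are Nielsen equivalent.

Suppose now that $\mathrm{Out}(S)$ is not cyclic. The following facts are in [GLS, §2.5 and Chapter 4].

We have $S=\mathbf G^\sigma\mathbf Z/\mathbf Z$, where $\mathbf G$ is a simply connected simple algebraic group over $\overline{\mathbb F}_p$ with centre $\mathbf Z$. Let $\varphi$ be the standard $p$-Frobenius and $\Gamma$ the group of pinned graph automorphisms. Then $\sigma=\varphi^f$, or $\sigma=\tau\varphi^f$ with $\tau\in\Gamma$ an involution. Put $q=p^f$.

Form the abstract group $E=\mathbf G\rtimes(\langle\varphi\rangle\times\Gamma)$, and call the exponent of $\varphi$ the *degree* of an element. With $E_\sigma=\{g\in E:[g,\sigma]\in\mathbf Z\}$,
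$$\mathrm{Aut}(S)=E_\sigma/\mathbf Z\langle\sigma\rangle=\widehat S\rtimes A,\qquad \mathrm{Out}(S)=D\rtimes A .$$
Here $\widehat S=(\mathbf G/\mathbf Z)^\sigma$, and $D=\widehat S/S$ is an abelian $p'$-group. The group $A$ is $C_f\times\Gamma$ in the untwisted case and $C_{2f}$ in the twisted case. We say $S$ has *type A* if $S=\mathrm{PSL}_n^\varepsilon(q)$. In that case $D$ is cyclic of order $(n,q-\varepsilon)$ and $A$ is abelian.

**(Q6)** Suppose $S$ is not of type A, or $S=\mathrm{PSL}_4(q)\cong\mathrm P\Omega_6^+(q)$ with $q\equiv1\pmod 4$. Then $\mathrm{Out}(S)=O\times C$, where $C\le A$ is cyclic and $O=D(O\cap A)$ is one of $C_2,S_3,C_2^2,D_8,S_4$. Moreover:

- $3$ divides $|O|$ only for $\mathrm P\Omega_8^+(q)$ and $E_6^\pm(q)$.
- If $O=C_2^2$, then $|C|$ is odd and $O\cap A\ne1$.
- If $O=D_8$ or $S_4$, then $S=\mathrm P\Omega^\pm_{2n}(q)$ with $q$ odd and $|D|=4$, and $|C|$ is odd in the twisted case.

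**(Q7)** Let $y$ be a graph automorphism of $S$ of prime order $r$.

- If $r=p$, then $C_S(y)$ involves $\mathrm{PSL}_2(q)$.
- If $r\ne p$, then $C_{\mathbf G}(y)^\circ$ is reductive and not a torus. For $r=2$ it has type $\mathrm{Sp}_n$ or $\mathrm{SO}_n$ in $\mathrm{SL}_n$, and type $\mathrm{SO}_j\times\mathrm{SO}_{2n-j}$ with $j$ odd in $\mathrm{Spin}_{2n}$.

A field or graph-field involution is induced by a Steinberg endomorphism $\sigma_0$ with $\sigma_0^2=\sigma$.

## 3. Reduction to a local statement

The case $d\le1$ is trivial, so let $F$ be free of rank $d\ge2$. A member of a basis of $F$ is *primitive*. By Euclid's algorithm, any homomorphism from $F$ to a cyclic group kills $d-1$ members of some basis.

Call two epimorphisms $F\to G$ *adjacent* if they agree on $d-1$ members of **some** basis. This defines a graph $\mathcal E(G)$, and a fixed basis identifies $\Sigma_d(G)$ with a spanning subgraph.

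The moves $x_i\mapsto x_i^{-1}$ and $x_i\mapsto x_ix_j$ generate $\mathrm{Aut}(F)$. Hence $\omega$ and $\omega\circ\alpha$ are connected in $\Sigma_d(G)$ for all $\alpha\in\mathrm{Aut}(F)$. It follows that $\mathcal E(G)$ and $\Sigma_d(G)$ have the same components, and that $G$-conjugate epimorphisms are connected.

**The local setting.** Let $N=S^n$ and $N\le L\le\mathrm{Aut}(N)$, with $L$ transitive on the simple factors. Put $K=L/N$ and fix an epimorphism $\pi:F\to K$. Let $\Omega$ be the set of epimorphisms $F\to L$ lifting $\pi$.

Put $Z=C_{\mathrm{Out}(N)}(K)$. Its preimage $X\le\mathrm{Aut}(N)$ is the group of automorphisms of $L$ that are trivial on $K$. It acts freely on $\Omega$, and two epimorphisms lie in the same orbit exactly when they have the same kernel.

Call $z\in Z$ *realised* if some lift $\gamma\in X$ centralises $\omega(x_1),\dots,\omega(x_{d-1})$ for some $\omega\in\Omega$ and some basis $x_1,\dots,x_d$.

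**Proposition 1.**

(a) *Any two members of $\Omega$ are joined within $\Omega$ by adjacencies and conjugations by elements of $N$.*

(b) *The realised elements generate $Z$.*

This is proved in §§5–7. We first deduce Theorem A.

**Lemma 2.** *Let $B=B_1\times\dots\times B_d$ be a finite abelian group, and let $W$ be empty or a coset of a subgroup of index at least $3$. Then $B\setminus W$ is connected under changes of one coordinate.*

*Proof.* Use induction on $d$, the case $d=1$ being trivial. Slice $B$ by the last coordinate. If some slice misses $W$, then that slice is connected and every point can be moved into it.

Otherwise $W$ meets every slice in a coset of the same index, and the rest of each slice is connected by induction. Two such cosets cannot cover $B_1\times\dots\times B_{d-1}$, so any two slices are joined. ∎

**Proof of Theorem A.** We show by induction on $|G|$ that $\mathcal E(G)$ is connected.

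Let $1\ne U\trianglelefteq G$. If $H\le G$ and $\langle H,g\rangle U=G$, then the number of elements of $gU$ that generate $G$ together with $H$ is
$$\sum_{M\ge H,\ MU=G}\mu(M,G)\,|M\cap U|,$$
where $\mu$ is the Möbius function of the subgroup lattice. This is independent of $g$ (Gaschütz's argument). So paths in $\mathcal E(G/U)$ lift to $\mathcal E(G)$ from any starting point. It therefore suffices to choose $U$ so that the epimorphisms lifting any given $\eta\in\mathcal E(G/U)$ lie in one component.

*Case 1: $G$ has an abelian minimal normal subgroup $U$.* A non-surjective lift of $\eta$ maps onto a complement of $U$. If there is no complement, all lifts are surjective and we are done.

Otherwise fix a complement $H$ and write the lifts as tuples $(g_i)=(h_iu_i)$, with $h_i\in H$ and $u_i\in U$. The non-surjective lifts correspond to derivations $H\to U$. They form a subgroup $W\le U^d$, which we may assume is proper.

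By Lemma 2 we may assume that $W$ has index $2$. Thus $W$ is given by $\sum f_i(u_i)=0$ for homomorphisms $f_i:U\to\mathbb F_2$. Generating tuples with the same pattern $(f_i(u_i))_i$ are clearly connected.

Suppose $f_i,f_j\ne0$ with $i\ne j$. As $U$ is not the union of two proper subgroups, there is $v\in U$ with $f_i(v)=f_j(v^{h_j})=1$. Replacing $(g_i,g_j)$ by $(g_iv,v^{-1}g_j)$ preserves $g_ig_j$, so it is an adjacency. It changes exactly the entries $i$ and $j$ of the pattern. These moves connect all possible patterns with sum $1$.

*Case 2: all minimal normal subgroups of $G$ are non-abelian.* We adapt an argument of [CL3] and [LN]. Choose a minimal normal subgroup $N$ with $L=G/C_G(N)$ as large as possible. Since $N$ is perfect and is the unique minimal normal subgroup of $L$, taking iterated commutators gives:

(†) If $\rho$ is an epimorphism onto $L$ and none of the normal subgroups $R_1,\dots,R_k$ lies in $\ker\rho$, then $\rho(\bigcap R_j)\ge N$.

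Consider the epimorphisms $G\to L$ that agree with the natural one modulo $N$. Let $\rho_1,\dots,\rho_\delta$ represent their $X$-orbits. The centralisers of the minimal normal subgroups of $G$ intersect trivially. So (†) and the maximality of $|L|$ give $\ker\rho_i=C_G(N_i)$ for distinct minimal normal subgroups $N_i$.

Put $U=N_1\times\dots\times N_\delta$. The $\rho_i$ identify $U$ with $N^\delta$, and $\eta$ induces $\pi:F\to K$. Lifts $\omega$ of $\eta$ correspond bijectively to tuples $(\omega_i)=(\rho_i\omega)$ of lifts of $\pi$.

We claim that $\omega$ is onto exactly when the $\omega_i$ lie in $\Omega$ and in distinct $X$-orbits. Necessity is clear. Conversely, put $R=\ker\eta$. Then $\omega_i(R)\ne1$, since otherwise $\omega_i$ would factor through $G/U$ and some $\rho_j$ would kill $U$. By (†), $\omega$ maps $R\cap\bigcap_{j\ne i}\ker\omega_j$ onto $N_i$. This proves the claim. Call such tuples *configurations*.

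The group $P\cong X\wr\mathrm{Sym}(\Omega/X)$ of $X$-equivariant permutations of $\Omega$ is transitive on configurations. Let $P_0$ be the subgroup that keeps every configuration in its component of $\mathcal E(G)$. We must show that $P_0=P$.

For $\omega\in\Omega$ and $\gamma\in X$, let $r(\omega,\gamma)\in P$ send $\omega$ to $\omega^\gamma$ and fix all other orbits pointwise. The following elements lie in $P_0$:

- for adjacent $\omega,\omega'$ in different orbits, the element interchanging $\omega^x$ and $\omega'^x$ for all $x\in X$;
- $r(\omega,\gamma)$, when $\omega$ and $\omega^\gamma$ are adjacent;
- $r(\omega,\gamma)$, when $\gamma\in N$.

Indeed, the first two preserve the values of every $\omega_i$ on the same $d-1$ basis elements. The third acts on a configuration as conjugation by an element of some $N_i$.

By Proposition 1(a), $P_0$ is transitive on $\Omega$. Its image in $\mathrm{Sym}(\Omega/X)$ contains a connected set of transpositions, so is the whole group. By transitivity, the subgroup $\{\gamma:r(\omega,\gamma)\in P_0\}$ is independent of $\omega$. By Proposition 1(b) it equals $X$. Hence $P_0=P$. ∎

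## 4. Proof of Theorem C

We must find an $N$-class in the coset $z$ that is invariant under $C_{\mathrm{Out}(N)}(z)$. First let $N=S$. If $\mathrm{Out}(S)$ is cyclic, take a power of a lift of a generator. Otherwise use the notation of §2.

**Lemma 3.** *For each $\tau\in\Gamma$ there is a $\mathbf G$-class $\mathcal K_\tau\subseteq\mathbf G\tau$ whose elements have connected centralisers in $\mathbf G$, and which is stable under $\varphi$, under $C_\Gamma(\tau)$, and under multiplication by $\mathbf Z$.*

*Proof.* Quasi-semisimple automorphisms of $\mathbf G$ have connected fixed-point groups [St, §8]. If $|\tau|=p$, then $\mathbf Z=[\mathbf Z,\tau]$, and the class of $\tau$ works.

Suppose $p\nmid|\tau|$. Let $\mathbf T$ be the standard maximal torus. Let $w$ be a product of simple reflections, one from each $\tau$-orbit, with a $\varphi$-fixed representative $\dot w$. Then $w\tau$ has no eigenvalue $1$ on the character lattice [Sp, §7]. Hence all elements of $\mathbf T\dot w\tau$ are $\mathbf T$-conjugate.

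Their $\mathbf G$-class is therefore stable under $\varphi$ and $\mathbf Z$. It is also stable under $C_\Gamma(\tau)$: this group is $\langle\tau\rangle$ if $\tau\ne1$, and if $\tau=1$ we use the conjugacy of Coxeter elements.

Let $\mathcal K_\tau$ consist of the $p'$-parts of the elements of this class. These are semisimple, and the stability properties persist because $\mathbf Z$ is a $p'$-group. ∎

Choose these classes $\Gamma$-equivariantly, so that their union $\mathcal K$ is a normal subset of $E$.

The moves $(g,h)\mapsto(h^{\pm1}g,h)$ and $(g,h)\mapsto(g,g^{\pm1}h)$ on $E^2$ preserve $[g,h]$ and commute with conjugation. For each integer $j$, fix a sequence of moves taking degrees $(j,f)$ to $(0,\gcd(j,f))$. This is a form of Shintani descent.

Call a pair of degrees $(j,f)$ *special* if the first entry of the transformed pair lies in $\mathcal K$. This property is preserved by $E$-conjugation and by multiplying the entries by elements of $\mathbf Z$.

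Fix $g_0\in E_\sigma$ representing $z$, and put $c=[g_0,\sigma]\in\mathbf Z$. We claim that the special pairs in $\mathbf Gg_0\times\mathbf G\sigma$ with commutator $c$ form exactly one $\mathbf G$-orbit.

After the moves, these are the pairs $(s,h)\in\mathcal K_\tau\times\mathbf G\sigma_0$ with $s^h=sc$. Here $\tau\in\Gamma$ and $\sigma_0\in\langle\varphi\rangle\times\Gamma$ commute, and $\sigma_0$ has positive degree. Fix $s$. By Lemma 3 the possible $h$ exist and form a coset of the connected group $C_{\mathbf G}(s)$. Each such $h$ acts on this group as a Steinberg endomorphism. By the Lang–Steinberg theorem they are all conjugate under it, which proves the claim.

All elements of $\mathbf G\sigma$ are $\mathbf G$-conjugate, and $\{g\in\mathbf Gg_0:[g,\sigma]=c\}=\mathbf G^\sigma g_0$. So the elements $g\in\mathbf G^\sigma g_0$ with $(g,\sigma)$ special form one $\mathbf G^\sigma$-class. Take such a $g$.

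Let $e\in E_\sigma$ represent an element centralising $z$. Comparing degrees gives $g^e\in\mathbf G^\sigma g\mathbf Z$. Since $\sigma^e\in\sigma\mathbf Z$, the pair $(g^e,\sigma)$ is special. Hence the images of $g$ and $g^e$ in $\mathrm{Aut}(S)$ are $S$-conjugate, as required.

Now let $N=S^n$. By the case just proved, we can choose an $S$-class $\kappa(a)\subseteq a$ for all $a\in\mathrm{Out}(S)$, equivariantly under $\mathrm{Out}(S)$. Consider those $\gamma\in z$ such that, on each simple factor lying in a $z$-cycle of length $\ell$, the power $\gamma^\ell$ induces an element of a chosen class. They form one $N$-class, and it is invariant under $C_{\mathrm{Out}(N)}(z)$. ∎

## 5. Proposition 1 for $n\ge2$

We identify a lift of $\pi$ with its tuple $(g_1,\dots,g_d)$ of values on a suitable basis. Along with (a) we prove:

(E) Every choice of $g_i\in\pi(x_i)$ for $i<d$ extends to a member of $\Omega$.

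This implies (b): given $z\in Z$, take $\gamma$ from Theorem C and choose $g_1,\dots,g_{d-1}\in C_L(\gamma)$.

### 5.1 Two factors

Choose a basis in which only $x_1$ interchanges the two factors. Identify the factors using an element of $\pi(x_1)$. Every element of $\pi(x_1)$ is then $N$-conjugate to some
$$g(w):(s_1,s_2)\mapsto(s_2^w,s_1),$$
where $w$ ranges over a fixed coset of $S$.

Call $y=(y_1,y_2)\in\pi(x_d)$ *strong* if $S\le\langle y_1,y_2\rangle$. Call $(w,y)$ *bad* if some $\alpha\in\mathrm{Aut}(S)$ satisfies $y_1^\alpha=y_2$ and $\alpha^{-2}=w$.

If $y$ is strong, then $H=\langle g(w),y\rangle$ is insoluble, so $H\cap N$ is non-trivial and projects onto both factors. If $H\cap N$ is a diagonal $\{(s,s^\alpha)\}$, then $(w,y)$ is bad. Thus $N\le H$ whenever $y$ is strong and $(w,y)$ is not bad.

By the Frobenius–Schur formula, (Q3) and (Q4), the number of square roots of an element of $\mathrm{Aut}(S)$ is at most
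$$\sum_\chi\chi(1)\le|\mathrm{Aut}(S)|^{0.705}\le5^{-0.235}|S|^{0.94}<0.54|S|.$$
So for fixed $w$, fewer than $0.54|S|^2$ elements $y$ are bad. Since $0.54<53/90$, (Q2) gives a strong $y$ with $(w,y)$ not bad. This proves (E).

For fixed strong $y$, the $\alpha$ with $y_1^\alpha=y_2$, if any, form a coset of $B=C_{\mathrm{Aut}(S)}(y_1)$. Then $B\cap B^\alpha=1$, so $|B|\le|\mathrm{Aut}(S)|^{1/2}<|S|/2$. Hence fewer than half of all $w$ are bad for $y$.

Take two members of $\Omega$, conjugated to have first entries $g(w)$ and $g(w')$. Change their last entries to strong $y$ and $y'$ with $(w,y)$ and $(w',y')$ not bad. Some $w''$ is bad for neither $y$ nor $y'$, so we may change both first entries to $g(w'')$. We can now make the last entries agree, and then the others. This proves (a).

### 5.2 At least three factors

Choose a basis in which $x_1$ moves as many of the $n$ factors as possible, say $s$ of them.

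The elements $x_1h$ with $h\in\langle x_2,\dots,x_d\rangle$ are primitive. By transitivity, each factor is fixed by at most half of the resulting permutations. Hence $s\ge n/2$. Also $s\ge3$, since otherwise two basis elements would act as distinct transpositions, and their product would move more points.

Let $m$ be $n$ minus the number of cycles of $x_1$. Then $m\ge2$ and $n\le4m$.

**Lemma 4.** *Fix any $g_i\in\pi(x_i)$ for $i<d$. Then more than half of the elements $g_d\in\pi(x_d)$ give $\langle g_1,\dots,g_d\rangle=L$.*

This gives (E). It also gives (a): any two choices of $(g_1,\dots,g_{d-1})$ have a common completion, so we can change these entries one at a time.

*Proof.* Take $g_d$ uniformly at random and put $H=\langle g_1,\dots,g_d\rangle$, so that $HN=L$. Write $N=S_1\times\dots\times S_n$, $o=|\mathrm{Out}(S)|$ and $\iota=|S|^{-0.295}<0.3$. We use the Aschbacher–Scott division of supplements into three types.

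*Step 1: proper projections.* In the Schreier graph on $\{1,\dots,n\}$, label the $x_k$-edge leaving $i$ by the isomorphism $S_i\to S_{ix_k}$ induced by $g_k$. The labels of the $n$ edges belonging to $x_d$ are independent and uniform in their outer classes.

Choose a spanning tree containing $m\ge2$ edges belonging to $x_1$. At least three $x_d$-edges lie outside it. Conditional on all other labels, their fundamental loops give independent uniform elements of three cosets of $S_1$ in $\mathrm{Aut}(S_1)$.

By (Q2), except with probability at most $11/150$, the group $N_H(S_1)$ induces all inner automorphisms of $S_1$. Assume that it does. Then $H\cap N$ is trivial or projects onto every factor.

*Step 2: complements.* If $H\cap N=1$, then $H\cong K$ gives a homomorphism $\theta:K_1\to\mathrm{Aut}(S_1)$ with image containing $S_1$, where $K_1$ is the stabiliser of $1$. The $S_1$-conjugacy class of $\theta$ determines the $N$-class of $H$, as one sees by normalising the labels on the tree.

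The kernel of $\theta$ is the centraliser of a non-abelian chief factor of $K_1$. There are fewer than $n$ such centralisers, since $\mathrm{Out}(S)$ is soluble and $2^n\nmid n!$. Each kernel gives at most $o$ classes of maps $\theta$.

The probability that $H$ lies in a given $N$-class of complements is at most $|C_N(g_1)|/|N|\le|S|^{-m}$. So this case has probability at most $4mo|S|^{-m}\le8o/|S|^2$.

*Step 3: diagonals.* Suppose $1\ne H\cap N\ne N$. By Scott's lemma, $H\cap N$ is a product of full diagonal subgroups over a block system. Refine this to a system $\mathcal B$ that is minimal subject to having blocks of size $r\ge2$, where a single block is allowed. Then $H$ normalises a product $T$ of full diagonals over $\mathcal B$.

There are at most $s-1$ such systems. Indeed, a block through a given point moved by $x_1$ contains another moved point, and distinct minimal blocks share at most one point.

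For each $\mathcal B$, at most $o$ of the $N$-classes of subgroups $T$ are $L$-invariant. This is because a class is specified by the outer classes of the isomorphisms linking factors in a block, and by minimality one link determines all the others.

Since $N_N(T)=T$, the probability that $g_d$ normalises $T$ is the reciprocal of the class size. So the probability that $H$ normalises some member of an invariant class is at most the proportion $\lambda$ of that class fixed by $g_1$.

Each block contributes $|S|^{r-1}$ choices to the class, and $\lambda$ is a product over the cycles of $x_1$ on blocks. The factors are bounded as follows.

- A cycle of $\ell\ge2$ blocks contributes at most $|S|^{-(\ell-1)(r-1)}$.
- A fixed block containing $c$ cycles, one of them a fixed point, contributes at most $|S|^{-(r-c)}$. Here one link from the fixed point to each other cycle determines an invariant diagonal.
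- A fixed block containing $c$ cycles and no fixed point contributes at most $|S|^{-(r-c-1)}$. Here we also need the link from a base point to its image.
- A fixed block of size $2$ whose points are interchanged contributes at most $\iota$.

For the last bound, the invariant diagonals, if any, correspond to the set $I$ of elements of $S$ inverted by some automorphism $\alpha$. If $u=tt'$ with $t,t'\in I$, then $u^t=(u^\alpha)^{-1}$. Hence $|I|^2\le\sum_u|C_S(u)|=k(S)|S|$, and (Q3) applies.

At most one system has $r=2$ with every block fixed by $x_1$. For that system $\lambda\le\iota^2$. For every other system the bounds above give $\lambda\le|S|^{-1}$ if $s=3$, and $\lambda\le|S|^{-1}\iota^{(s-4)/2}$ if $s\ge4$. Since $(s-1)\iota^{(s-4)/2}\le3$ for $s\ge4$, this case has probability at most $o(\iota^2+3/|S|)$.

Altogether, by (Q4),
$$\Pr(H\ne L)\le\frac{11}{150}+\Big(\frac{|S|}5\Big)^{1/3}\Big(|S|^{-0.59}+\frac3{|S|}+\frac8{|S|^2}\Big).$$
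The right side decreases with $|S|$ and is less than $0.41$ at $|S|=60$. ∎

## 6. Proposition 1(a) for $N=S$

From now on $N=S$, and $n$ is a dimension parameter. Define $O_1\le\mathrm{Out}(S)$ to be trivial if $\mathrm{Out}(S)$ is cyclic. Otherwise let $O_1=D\Gamma$ for untwisted $S$ and $O_1=D$ for twisted $S$. In all cases $\mathrm{Out}(S)/O_1$ is cyclic.

**Lemma 5.** *If $Sy\in O_1$ and $\langle y\rangle\cap S=1$, then $C_S(y)$ contains a non-identity element of order coprime to $m=|y|$.*

*Proof.* Assume $m>1$. If $p\nmid m$ and the connected centraliser of $y$ in $\mathbf G$ is not a torus, then $C_S(y)$ has an element of order $p$ and we are done.

Suppose first that $y\notin\widehat S$. Then $m\in\{2,3,4\}$, and (Q7) handles $m=2,3$. If $m=4$, then $p$ is odd and $\mathbf G=\mathrm{Spin}_{2n}$ with $n\ge4$. Up to triality, $y$ is induced by an orthogonal matrix $M$ with $M^4=\pm1$.

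If the connected centraliser were a torus, the eigenvalues $\pm1$ would have multiplicity at most $2$ and the others at most $1$. As $M$ has at most four eigenvalues, this would force $2n\le6$.

Now let $y\in\widehat S$. Then $m$ divides the exponent of $D$, and $y$ lies in a maximal torus. Unless $S=\mathrm{PSL}_n^\varepsilon(q)$ and $m=n$, the Dynkin diagram contains a path with $m$ nodes. Two of the $m+1$ partial sums of the corresponding simple roots take the same value on $y$. Their difference is a root that is trivial on $y$, so the connected centraliser is not a torus.

It remains to treat $S=\mathrm{PSL}_n^\varepsilon(q)$ with $m=n$. If $n=2$, then $y$ lies in a cyclic torus of order $q\pm1$, which meets $S$ in a subgroup of odd order $(q\pm1)/2>1$.

Let $n\ge3$ and $Q=\varepsilon q$, so that $n\mid Q-1$. Lift $y$ to $M\in\mathrm{GL}_n^\varepsilon(q)$. We may assume that $M$ has distinct eigenvalues, so its characteristic polynomial is $t^n-\mu$.

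Now $\det M=(-1)^{n-1}\mu$ generates the group of determinants modulo $n$th powers. Hence $\mu^{(Q-1)/n}$ has order $k=n$, or order $k=n/2$ with $n\equiv2\pmod4$. In either case $k\ge3$.

The map $\lambda\mapsto\lambda^Q$ has orbits of length $k$ on the eigenvalues, so $M$ centralises a cyclic group of order $|Q^k-1|$. By Zsigmondy's theorem, some prime divides $Q^k-1$ but not $Q-1$. The only exception would give the non-simple group $\mathrm{PSU}_3(2)$. An element of this prime order gives the required element of $C_S(y)$. ∎

For primitive $x\in F$ put $\Omega_x=\{\omega\in\Omega:\omega(x)\text{ is non-split}\}$.

*Each $\Omega_x$ lies in one component of $\Omega$.* Extend $x=x_1$ to a basis and take $\omega,\omega'\in\Omega_x$. By (Q1), some $h\in\pi(x_2)$ generates a group containing $S$ with each of $\omega(x_1)$ and $\omega'(x_1)$. Change both second entries to $h$. The other entries can then be made to agree one at a time.

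*If $x_1,x_2$ lie in a common basis, then $\Omega_{x_1}\cap\Omega_{x_2}\ne\emptyset$.* By (Q1) and inspection of $\mathrm{Sym}(6)$, every coset of $S$ contains a non-split element. Applying (Q1) again gives non-split elements of $\pi(x_1)$ and $\pi(x_2)$ that generate a group containing $S$, unless both cosets are $\mathrm{Sym}(6)\setminus\mathrm{Alt}(6)$. In that case use $(1\,2\,3\,4\,5\,6)$ and $(1\,2)(3\,4\,5)$.

Any two bases are linked by moves changing one member. So all the sets $\Omega_x$ lie in one component.

Finally, choose a primitive $x$ with $\pi(x)\in O_1$, and let $\omega\in\Omega\setminus\Omega_x$. Put $y=\omega(x)$ and take $c$ from Lemma 5. Then $yc$ is non-split and $y\in\langle yc\rangle$. So replacing $y$ by $yc$ moves $\omega$ to an adjacent member of $\Omega_x$. ∎

## 7. Proposition 1(b) for $N=S$

Let $Y\le Z$ be generated by the realised elements. Call the image $(a_1,\dots,a_d)$ of a basis under $\pi$ a *basic tuple*, and its entries *primitive cosets*. We may conjugate the whole situation by $\mathrm{Aut}(S)$.

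Suppose that a lift $\gamma$ of $z\in Z$ centralises elements $g_i\in a_i$ for $i<d$. Then $z$ is realised in each of the following situations.

**(R0)** $\langle g_1,\dots,g_{d-1}\rangle\cap\langle S,a_d\rangle\ne1$. This holds, for example, if some $g_i$ is non-split.

**(R1)** $p$ is odd, $g_1$ is an involution, and $C_S(g_1,\dots,g_{d-1})$ has a *good component*. By this we mean a subnormal quasisimple classical group in characteristic $p$, not of type $A_1$.

Statement (R0) is immediate from (Q1).

For (R1), a good component $J$ has an $\mathrm{Aut}(J)$-invariant class of elements of order $p$. Take the short root elements if $J$ is symplectic, and the long root elements otherwise. Multiplying over the $\langle\gamma\rangle$-conjugates of $J$ gives a $\gamma$-invariant class of their product. After adjusting $\gamma$ by an element of that product, $\gamma$ centralises a member $u$ of the class. Replace $g_1$ by the non-split element $g_1u$ and apply (R0).

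Theorem C, (Q4) and (R0) show that $Y=Z$ unless

$(*)$ no primitive coset is trivial, and $\langle a_1,\dots,a_{d-1}\rangle\cap\langle a_d\rangle=1$ for every basic tuple.

Assume $(*)$. Then $K$ is not cyclic, so the Lie notation of §2 applies.

### 7.1 The case $d=2$

Two further rules follow from (R0).

**(R2)** A power of a primitive coset is realised if it lies in $Z$. To see this, take the same power of a non-split element of the coset.

**(R3)** If $a\in A$ is primitive and some $u\in C_S(A)$ has $u^{|a|}\ne1$, then $Z\cap A\le Y$. Indeed, $Z\cap A$ centralises the non-split element $au$.

The group $C_S(A)$ contains a group of Lie type over $\mathbb F_p$, obtained by folding the diagram by $C_\Gamma(\sigma)$. This gives the following information about the exponent of $C_S(A)$.

- It is divisible by $p$ and by another prime, so it does not divide $4$.
- For $\mathrm P\Omega_8^+(q)$ and $E_6^\pm(q)$ it is divisible by $7$, since the folded group is $G_2(p)$ or $F_4(p)$.
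- For $\mathrm{PSL}_n^\varepsilon(q)$ it exceeds $n$. The folded group has a unipotent Jordan block of size at least $\max(2,n-1)$, so the exponent is at least twice that.

**Case 1: $S=\mathrm{PSL}_n^\varepsilon(q)$, and some basic pair $(a,b)$ has $b\in D$.**

Suppose first that $|b|<n$. Consider the images in $\widehat S$ of the matrices in $\mathrm{GL}_n^\varepsilon(q)$ with minimal polynomial of the form $t^n-\mu$. They have order $n$ and form an $\mathrm{Aut}(S)$-invariant set.

Such a matrix exists for every $\mu$ with $\mu^{q-\varepsilon}=1$. Its determinant is $(-1)^{n-1}\mu$, and rescaling changes $\mu$ by an $n$th power. So the set meets $b$ in exactly one $\widehat S$-class.

This is a single $S$-class. The algebraic centraliser of the matrix is the unit group of $\overline{\mathbb F}_p[t]/(t^n-\mu)$. On its maximal torus, the determinant is the product of the coordinates raised to a power of $p$. The kernel is therefore connected, and by Lang's theorem the finite centraliser contains every determinant.

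The class is $Z$-invariant and its elements are non-split, so (R0) gives $Y=Z$.

Suppose next that $|b|=n$. Then $D=\langle b\rangle$, and after multiplying $a$ by a power of $b$ we have $a\in A$. The $A$-part of any element of $Z$ centralises $D$, so it is central in $\mathrm{Out}(S)$. Hence $Z=(Z\cap D)(Z\cap A)$.

By $(*)$ we have $\langle ba\rangle\cap\langle a\rangle=1$, so $|a|\le|ba|\le|K:\langle a\rangle|=n$. Now (R2) and (R3) give $Y=Z$.

**Case 2: $S$ has type A, and no primitive coset lies in $D$.**

Here $KD/D$ is not cyclic. So $S=\mathrm{PSL}_n(q)$ with $n\ge3$ and $f$ even, and there is a primitive coset $b\in D\tau$, where $\Gamma=\langle\tau\rangle$. Since $\tau$ inverts $D$, we have $|b|=2$.

If $|D|$ is odd, conjugate so that $b=\tau$. Then $Z\le A$ and (R3) applies.

Suppose $|D|$ is even and $n\ge6$. By Theorem C, each $z\in Z$ has a lift centralising some $y\in b$. Either $y$ is non-split, or it is a graph involution whose centraliser has a good component by (Q7). So (R0) or (R1) applies.

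This leaves $\mathrm{PSL}_4(q)$ with $q$ an odd square and $KD/D$ non-cyclic. We include it in the next case.

**Case 3: $\mathrm{Out}(S)=O\times C$ as in (Q6).**

Let $K_O$ be the projection of $K$ to $O$, and let $e$ be its exponent. Then $Z=C_O(K_O)\times C$.

Choose a basic pair $(a,b)$ with $b\in O$. Then $a^e=(ab)^e$, so $a^e=1$ by $(*)$, and $K$ has exponent $e$. Now $e$ divides $12$, and it divides $4$ except for $\mathrm P\Omega_8^+(q)$ and $E_6^\pm(q)$. Thus (R3) gives $C\le Y$ whenever some primitive coset is conjugate into $A$.

*Suppose $K_O$ is non-abelian.* Then one of $a,b,ab$ has $O$-component conjugate into $A$. It is an involution if $K_O=S_3$, a conjugate of a graph involution if $K_O=D_8$, and a $3$-cycle if $K_O=A_4$ or $S_4$. Hence $C\le Y$.

We have $C_O(K_O)=1$ unless $K_O=D_8$. In that case one of $a,b,ab$ has $O$-component of order $4$. Its square generates $Z$ modulo $C$ and is realised by (R2).

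*Suppose $K_O$ is abelian.* Then $K\le Y$ by (R2).

- If $K_O$ is cyclic and self-centralising in $O$, then $Z=KC$ and some primitive coset lies in $C$. So $Y=Z$. This covers $e\in\{3,4\}$ and $O\in\{C_2,S_3\}$.
- If $O=C_2^2$, then $K=O$ contains a primitive coset in $A$, and again $Y=KC=Z$.

In the remaining case, $K\cong C_2^2$ and $S=\mathrm P\Omega^\pm_{2n}(q)$ with $q$ odd. All non-identity elements of $K$ are primitive.

If $K\ne D$, choose $b\in K\setminus D$, taking $b\in D\varphi^{f/2}$ when $S=\mathrm{PSL}_4(q)$. Every involution in $b$ is a field, graph-field or graph automorphism, the last only when $n\ge4$. By (Q7) its centraliser has a good component. As in Case 2, Theorem C with (R0) and (R1) gives $Y=Z$.

If $K=D$, then $S=\mathrm P\Omega_{2n}^+(q)$ with $n\ge4$ even, and $Z=K\times\langle\varphi\rangle$. Let $y$ act as $-1$ on a non-degenerate plane of non-square discriminant, and trivially on its orthogonal complement. Its spinor norm is non-trivial, so $Sy\in D\setminus\{1\}$.

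These planes form one $\varphi$-invariant $S$-orbit, so the $S$-class of $y$ is $\varphi$-invariant. Also $C_S(y)$ has a good component of type $\Omega^\pm_{2n-2}(q)$. By (R1), $\varphi\in Y$.

### 7.2 The case $d\ge3$

By (Q5) and $(*)$, we have $d=d(K)$.

A subgroup $K\le S_4\times C$ whose projection $K_O$ contains $A_4$ is $2$-generated. Indeed, one can choose $(o,c)\in K$, with $c$ generating the projection to $C$, and $b\in K\cap O$, such that $\langle o,b\rangle=K_O$ and $\langle b\rangle K_O'=K\cap O$.

It follows from §2 that $K$ has a cyclic normal subgroup $D_0$ with $K/D_0\le C_2\times C_j$ for some $j$. Hence $d=3$, and some basic triple has $a_3\in D_0$.

Let $w\in\langle a_1,a_2\rangle\cap D_0$. By $(*)$, the elements $w$ and $a_3$ have coprime orders, so $w\in\langle a_3w\rangle$. Applying $(*)$ to $(a_1,a_2,a_3w)$ gives $w=1$. Thus $[a_1,a_2]=1$. Repeating this with $a_1a_3$ in place of $a_1$, and with $a_2a_3$ in place of $a_2$, shows that $K$ is abelian.

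By $(*)$, every basic triple now decomposes $K$ as a direct product of cyclic groups. Hence $|a_i|=|a_ia_k|=|a_k|$ for $i\ne k$. Since $K$ has a $2$-generated subgroup of index at most $2$, we get $K\cong C_2^3$. Every ordered basis of this vector space is a basic triple.

By §2, $q$ is an odd square. Moreover, $S$ is $\mathrm{PSL}_n(q)$ with $n\ge6$ even, or $\mathrm P\Omega_{2n}^+(q)$ with $n\ge3$.

Fix $z\in Z$ and take $\gamma$ from Theorem C. By (R0) we may assume that every element of $C_L(\gamma)\setminus S$ is an involution. Any two of them in different cosets commute, because their product is also an involution.

*Linear case.* Choose such involutions $g_1\in\widehat S\varphi^{f/2}$ and $g_2\in\widehat S\tau$. By (Q7), $C_S(g_1,g_2)$ has a good component of type $\mathrm{Sp}_n(\sqrt q)$ or $\Omega_n^\pm(\sqrt q)$. So $z$ is realised by (R1).

*Orthogonal case.* We derive a contradiction. We can choose such an involution $g_1$ induced by a Steinberg endomorphism $\sigma_0$ that satisfies $\sigma_0^2=\sigma$ and inverts $\mathbf Z$:

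- If $\mathbf Z\cong C_2^2$, use the involution in $K\cap C$.
- If $\mathbf Z\cong C_4$, then $KD/D$ contains both $\varphi^{f/2}$ and $\tau\varphi^{f/2}$, and one of these inverts $\mathbf Z$.

Since $A$ has no subgroup $C_2^3$, we have $K\cap D\ne1$. So we can choose $g_2\in\widehat S\setminus S$ commuting with $g_1$. Lift $g_2$ to $g\in\mathbf G$. Then $g^{\sigma_0}=gc$ with $c\in\mathbf Z$, and so $g^\sigma=gcc^{\sigma_0}=g$. This gives $g_2\in S$, a contradiction.

This completes the proof of Proposition 1, and hence of Theorem A. ∎
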